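# Symplectic spreads of PG(3,q) in large characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Bruyn, Goryainov, Haemers and Shalaginov obtained divisible design graphs from symplectic spreads and asked how many such spreads $\mathrm{PG}(3,q)$ has when $q$ is odd. The answer is known for prime $q$. We prove that, for every $h$ and every sufficiently large prime $p$, each symplectic spread of $\mathrm{PG}(3,p^h)$ is regular or a Kantor spread. Equivalently, each ovoid of $Q(4,p^h)$ is an elliptic quadric or a Kantor ovoid. Hence there are exactly $\lfloor h/2\rfloor+1$ of them up to equivalence. Nothing is assumed about the group or the equation of the spread. The main step shows that an arbitrary ovoid lies on a variety over $\mathbb F_p$ of dimension $2h$ and bounded degree.

*Keywords:* symplectic spread; ovoid; generalized quadrangle; divisible design graph; Frobenius splitting

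*MSC 2020:* 05B25, 05E30, 51A50, 14G15

## 1. Introduction

A *symplectic spread* of $\mathrm{PG}(3,q)$ is a partition of its points into lines that are totally isotropic for a given symplectic polarity. Under the Klein correspondence it becomes an *ovoid* of the parabolic quadric $Q(4,q)$, that is, a set meeting every line of the quadric exactly once. Throughout, $q=p^h$ with $p$ an odd prime.

In coordinates, an ovoid consists of a point $\infty$ and a set of $q^2$ vectors $(a,b,c)\in\mathbb F_q^3$ such that $b^2-ac$ vanishes on no difference of two distinct members. For a nonsquare $\nu\in\mathbb F_q$ and $0\le k<h$, the set
$$K_k=\{\infty\}\cup\{(a,b,\nu a^{p^k}): a,b\in\mathbb F_q\}$$
is an ovoid. The ovoid $K_0$ is an elliptic quadric and corresponds to the regular spread. The others are the *Kantor ovoids* [15]. All further known examples with $q$ odd have characteristic $3$; see [15, 21, 24].

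De Bruyn, Goryainov, Haemers and Shalaginov [12] used symplectic spreads to construct divisible design graphs from the symplectic graph. They asked for the number of non-equivalent symplectic spreads of $\mathrm{PG}(3,q)$ and for the numbers of graphs that result [12, Problems 3–5].

Ball, Govaerts and Storme [4] proved that all ovoids of $Q(4,q)$ are elliptic quadrics when $q$ is prime. For $h\ge2$, the general classification results need an extra hypothesis. Ball, Blokhuis and Lavrauw [3] treated ovoids whose affine part is an additive group, for $p\ge4h^2-8h+2$. Bartoli and Durante [5] treated ovoids $c=f(a,b)$ with $f$ of small degree. Our main result needs no such hypothesis.

**Theorem 1.** *For every $h\ge1$ there is a number $p_0(h)$ such that, for every prime $p\ge p_0(h)$, each ovoid of $Q(4,p^h)$ is an elliptic quadric or a Kantor ovoid.*

Some restriction on $p$ is necessary, because of the examples in characteristic $3$. The symplectic condition is also essential. Without it, even the number of semifield spreads of $\mathrm{PG}(3,q)$ is not bounded by a polynomial in $q$, by recent work of Kölsch, Santonastaso and Zhou [18].

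For the problems in [12] we obtain the following.

**Theorem 2.** *Fix $h$, and let $q=p^h$ with $p$ sufficiently large. Then $\mathrm{PG}(3,q)$ has exactly $\lfloor h/2\rfloor+1$ non-equivalent symplectic spreads. Applied to $Sp(4,q)$, the construction of [12, Theorem 6] gives exactly $\lfloor h/2\rfloor+1$ non-isomorphic graphs, and that of [12, Theorem 7] gives $2^{q^2-O(\log q)}$.*

An ovoid is given only as a finite set, so we first have to find algebraic structure in it. We use the following statement about arbitrary point sets over prime fields.

**Theorem 3.** *For all $n$ and $\varepsilon>0$ there is a constant $C$ with the following property. If $p\ge C$ is prime and $S\subseteq\mathbb F_p^n$ is nonempty, then there are a polynomial $P$ of degree at most $\varepsilon p$ and an absolutely irreducible variety $Z$ of degree at most $C$, both over $\mathbb F_p$, such that the set $\{x\in S:P(x)\ne0\}$ lies on $Z$ and has at least $p^{\dim Z}/C$ points.*

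For an ovoid, a congruence of Ball [2] allows us to determine $\dim Z$.

**Theorem 4.** *For every $h$ there is a constant $C$ such that the affine part of any ovoid of $Q(4,p^h)$, regarded as a subset of $\mathbb F_p^{3h}$, is covered by at most $C$ absolutely irreducible varieties over $\mathbb F_p$, each of dimension $2h$ and degree at most $C$.*

Theorem 1 is then proved by identifying these varieties through their tangent spaces and focal loci.

Several ideas are borrowed. Theorem 3 combines the splitting primes of Aberbach and Enescu [1] with the method of Stöhr and Voloch [22]. Minimal log canonical centres are used to separate points, as in work on Fujita's conjecture [16]. Lemma 5 is a relative of Tao's algebraic regularity lemma [23]. The use of character sums in Lemma 7 follows the spirit of [3].

Section 2 collects the background. Theorems 3, 4, 1 and 2 are proved in Sections 3, 4, 5 and 6, respectively. Section 7 contains open problems.

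## 2. Preliminaries

### 2.1. The affine model

Let $V=\mathbb F_q^3$ and $Q(a,b,c)=b^2-ac$, and let $B$ be the symmetric bilinear form with $B(u,u)=Q(u)$. A nonzero vector with $Q(u)=0$ is called *null*. We write $\mathcal Q$ for the parabolic quadric and $\chi$ for the quadratic character of $\mathbb F_q$.

The map $u\mapsto\langle(1,u,Q(u))\rangle$ identifies $V$ with the set of points of $\mathcal Q$ not collinear with a point $\infty$, which can be chosen freely. Points $u,v\in V$ are collinear exactly when $Q(u-v)=0$. For an ovoid $O$ we choose $\infty\in O$ and put $U=O\setminus\{\infty\}$.

A plane or a tangent hyperplane contains at most $q+1$ points of $O$. A point of $\mathcal Q$ outside $O$ is collinear with exactly $q+1$ points of $O$. Since $q$ is odd, three pairwise non-collinear points have at most two common neighbours.

Put $n=3h$ and identify $V$ with $\mathbb F_p^n$, with coordinates $t_1,\dots,t_n$. For $i\in\mathbb Z/h$, the map $u\mapsto u^{p^i}$ is given by a triple $u_i$ of linear forms in $t$. Over $\mathbb F_q$ these forms are coordinates, so
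$$\mathbb A^n=V_0\times\dots\times V_{h-1},$$
and the Galois group permutes the three-dimensional factors cyclically. The polynomial
$$N(t)=\prod_i Q(u_i)$$
has coefficients in $\mathbb F_p$. Its value at $u\in V$ is the norm of $Q(u)$.

Let $\mathcal P_k$ be the $\mathbb F_q$-span of the products $\prod_i f_i(u_i,Q(u_i))$ with $\deg f_i\le k$. It contains all polynomials in $t$ of degree at most $k$, and $\mathcal P_k\mathcal P_l\subseteq\mathcal P_{k+l}$.

**Lemma 1.** *If $f\in\mathcal P_{p-2}$, then $\sum_{u\in U}f(u)=0$.*

*Proof.* Every hyperplane meets $O$ in $1$ modulo $p$ points [2, 4]. So the polynomial $\sum_{o\in O}(o\cdot X)^{q-1}$ vanishes on $\mathbb F_q^5$, and hence is zero. Expand $(o\cdot X)^{q-1}=\prod_i(o\cdot X)^{(p-1)p^i}$. The multinomial coefficients are nonzero, and different terms give different monomials in $X$. Therefore every form of degree $p-1$ in each of $o,o^p,\dots,o^{p^{h-1}}$ sums to zero over $O$. The homogenization of $f$ to such a form vanishes at $\infty$. ∎

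**Lemma 2.** *Let $T\subseteq V$ be an $\mathbb F_p$-subspace of size $q^2$, and let $T^\perp$ be its orthogonal complement for $\operatorname{Tr}B$. Then $Q$ has $q+\sum_{\xi\in T^\perp}\chi(Q(\xi))$ zeros on $T$.*

*Proof.* A vector $\xi\neq0$ is orthogonal to $1+\chi(Q(\xi))$ null directions. So the Fourier transform of the indicator of $\{Q=0\}$ is $q\chi(Q(\xi))$ at $\xi\ne0$, and it is $q^2$ at $0$. Now apply Poisson summation. ∎

### 2.2. The Cartier map

Let $R=\mathbb F_p[t_1,\dots,t_n]$. Call a monomial *reduced* if all its exponents are less than $p$. There is a unique additive map $\kappa:R\to R$ with
$$\kappa(f^pg)=f\kappa(g)$$
that sends $(t_1\cdots t_n)^{p-1}$ to $1$ and the other reduced monomials to $0$. It satisfies $\deg\kappa(f)\le(\deg f)/p$ and extends to perfect extensions of $\mathbb F_p$. An affine change of coordinates changes it only by a nonzero constant factor; see [7, Section 1.3].

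For $x\in\mathbb F_p^n$, let $\mathfrak m_x$ be its maximal ideal, and let $\mathfrak m_x^{[p]}$ be generated by the $(t_j-x_j)^p$. We call $G\in R$ *active at $x$* if $G\notin\mathfrak m_x^{[p]}$. This holds exactly when $\kappa(Gg)(x)\ne0$ for some $g\in R$, and $g$ can then be taken to be a reduced monomial.

**Lemma 3.** *We have $\kappa(\mathcal P_k)\subseteq\mathcal P_{k/p+2}$.*

*Proof.* In the coordinates $u_i$, the map $\kappa$ acts on each factor separately. In one factor, if $g$ has degree $l$, then $\kappa(Q^jg)=Q^{\lfloor j/p\rfloor}\kappa(Q^{j\bmod p}g)$, and the last term has degree at most $2+l/p$. ∎

### 2.3. Varieties of bounded degree

In Sections 4 and 5 we fix $h$, an ovoid for each prime in an infinite set, and a non-principal ultrafilter on that set. Statements involving $p$, including $o(1)$ and $O(1)$, are understood along the ultrafilter. It suffices to prove Theorems 1 and 4 in this sense, since we may start from a sequence of counterexamples.

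Let $F$ be the ultraproduct of the fields $\mathbb F_p$. It has characteristic zero, and we identify $\bar F$ with $\mathbb C$. A variety over $F$ amounts to a sequence of varieties over $\mathbb F_p$ given by boundedly many equations of bounded degree. A *general* point is one outside some proper closed subset.

We use the theorems of Lang–Weil and Chebotarev in their uniform forms [19, 10, 13]. If $Y$ is absolutely irreducible over $F$, then
$$|Y(\mathbb F_p)|=(1+o(1))p^{\dim Y}.$$
If moreover $\tau$ is a complex representation of the group of a finite étale Galois cover of $Y$, then the mean of $\operatorname{tr}\tau(\mathrm{Frob}_y)$ over $Y(\mathbb F_p)$ tends to the trace of Frobenius on the vectors fixed by the geometric monodromy group.

A subset of $Y(\mathbb F_p)$ is *large* if its density does not tend to zero.

### 2.4. Log canonical thresholds

Let $x$ be a point of a smooth variety $Z$ in characteristic zero, and let $\mathfrak a\ne0$ be an ideal vanishing at $x$. The threshold $\operatorname{lct}_x(\mathfrak a)$ is the minimum of $A(E)/\operatorname{ord}_E\mathfrak a$ over the divisors $E$ over $Z$ whose centre contains $x$. Here $A(E)$ is the log discrepancy. The minimum is attained on any log resolution, and the centres of minimizing divisors are the *log canonical centres*. We need three facts.

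**(L1)** For a principal ideal there is a unique minimal log canonical centre through $x$, and it is normal at $x$ [16, Section 1].

**(L2)** We have $\operatorname{lct}_x(f)\le\dim Z/\operatorname{mult}_xf$. If both sides equal $1$, then the projectivized tangent cone of $f$ has threshold $1$ at all its points. This is adjunction [17, Theorem 5.50] on the blow-up of $x$.

**(L3)** Suppose that the data are defined over $F$. In characteristic $p$, let $k_p$ be the largest $k$ with $\mathfrak a^k\not\subseteq\mathfrak m_x^{[p]}$ in $\mathcal O_{Z,x}$. Then $k_p\le(\operatorname{lct}_x(\mathfrak a)+o(1))p$, with equality if $\mathfrak a$ is principal.

Fact (L3) follows from the convergence of F-pure thresholds to log canonical thresholds, which holds uniformly over a finitely generated ring of definition; see [14, Theorem 6.8] and [20, Sections 1 and 3].

## 3. Proof of Theorem 3

**Lemma 4.** *Let $S\subseteq\mathbb F_p^n$ be nonempty, and let $k\ge n$. There are a prime ideal $I\subset R$, polynomials $G$ and $P$, and a number $d$ with $k\le d\le2\cdot3^nk$, such that the following hold with $\varphi(f)=\kappa(Gf)$.*

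1. *We have $\deg P\le2d$, and $S'=\{x\in S:P(x)\ne0\}$ is a nonempty subset of the zero set of $I$.*
2. *Every polynomial of degree at most $k$ that vanishes on $S$ lies in $I$.*
3. *Near each point of $S'$, the ideal $I$ is generated by polynomials of degree at most $d$.*
4. *We have $\deg G\le pd$, $\varphi(I)\subseteq I$ and $\varphi(R)\not\subseteq I$.*

*Proof.* For a polynomial $G$, put $d=k+n+(\deg G)/(p-1)$, and let $S_G$ be the set of points of $S$ at which $G$ is active. Start with $G=1$. If some $f$ of degree at most $d$ vanishes on $S_G$ and $S_{Gf}\ne\emptyset$, replace $G$ by $Gf$.

After $j$ steps, $G$ vanishes to order at least $j$ on $S_G$. So there are at most $n(p-1)$ steps. Each multiplies $d$ by at most $1+1/(p-1)$, which gives the bound on $d$. Fix the final $G$.

Call an ideal $I$ *stable* if $\varphi(I)\subseteq I$. For any ideal $I$, the ideal $\varphi(I)$ is generated by the elements $\varphi(fg)$, where $f$ runs through generators of $I$ and $g$ through the reduced monomials. These satisfy
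$$\deg\varphi(fg)\le d+(\deg f-d)/p.\tag{1}$$
Let $J$ be generated by the polynomials of degree at most $d$ that vanish on $S_G$. By (1) and the stopping rule, $J$ is stable.

Let $x\in S_G$, and choose a reduced monomial $g_x$ with $\varphi(g_x)(x)\ne0$. If $I$ is stable, then $I$ and $\varphi(I)$ agree near $x$, because $f\varphi(g_x)=\varphi(f^pg_x)$. Iterating (1) shows that every stable ideal is generated near $x$ by its elements of degree at most $d$.

The largest stable ideal contained in $\mathfrak m_x$ is
$$I_x=\{f:\varphi^r(fR)\subseteq\mathfrak m_x\text{ for all }r\ge0\}.$$
It is prime. Indeed, suppose that $v=\varphi^r(af)$ and $v'=\varphi^s(bf')$ are nonzero at $x$. Then
$$\varphi^{r+s}\bigl((bf'v^{p^s-1})^{p^r}af\bigr)=vv',$$
so $ff'\notin I_x$.

Choose $x\in S_G$ with $I=I_x$ minimal under inclusion. If $y\in S_G$ and $I_y\ne I$, then $I_y\not\subseteq\mathfrak m_x$. The intersection of these ideals $I_y$ is stable, so it contains a polynomial $P_1$ of degree at most $d$ with $P_1(x)\neq0$. Put $P=P_1\varphi(g_x)$. If $y\in S$ and $P(y)\ne0$, then $y\in S_G$ and $I_y=I$. Since $J\subseteq I$, all four statements follow. ∎

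We now prove Theorem 3. Choose $\varepsilon_1$ small in terms of $\varepsilon$ and $n$, and then each $\varepsilon_{j+1}$ small in terms of $\varepsilon_j$ and $n$.

Start with $Z=\mathbb A^n$ and $S'=S$, and write $e=\dim Z$. If $e\ge1$ and some polynomial of degree at most $\varepsilon_ep$ vanishes on $S'$ but not on $Z$, apply Lemma 4 to $S'$ with $k=\varepsilon_ep$. Replace $Z$ by the zero set of the new ideal and $S'$ by the new subset. By parts 2 and 3, the new variety is properly contained in the old one. So the process stops after at most $n$ steps, and the product $P$ of the polynomials used has degree at most $\varepsilon p$.

If it stops with $e=0$, we are done. Otherwise,
$$\text{a polynomial of degree at most }\varepsilon_ep\text{ vanishing on }S'\text{ vanishes on }Z.\tag{2}$$
Polynomials in $e$ algebraically independent coordinates give $|S'|\ge(\varepsilon_ep)^e/e!$. We may assume $e<n$, and we take $I$, $d$ and $\varphi$ from the last application of Lemma 4. Then $d\le2\cdot3^n\varepsilon_{e+1}p$.

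By part 3, some $n-e$ elements of $I$ of degree at most $d$ have a maximal Jacobian minor $\Delta$ that is nonzero on $Z$. By (2), $\Delta$ is nonzero at a point of $S'$. So $Z$ has a smooth rational point and is absolutely irreducible. Renumber so that $t_1,\dots,t_e$ are local coordinates on $Z$ wherever $\Delta\ne0$, and let $\partial_1,\dots,\partial_e$ be the corresponding derivations. Each $\Delta\partial_j$ has polynomial coefficients of degree at most $nd$.

Choose integers $m$ and $M$, depending only on $n$ and $\varepsilon_e$, with
$$M\ge 4nm/\varepsilon_e,\qquad r:=\binom{m+e+1}{e+1}>M^e.$$
We claim that $\deg Z\le m$. Below, implied constants depend only on $n$ and $m$, so that $O(d)$ is small compared with $\varepsilon_ep$.

Suppose that $\deg Z>m$. A general projection maps $Z$ onto a hypersurface of the same degree in dimension $e+1$. Hence there are $b_1,\dots,b_r\in R$ of degree at most $m$ that are linearly independent on $Z$. The system
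$$\sum_j a_j\,\partial^\alpha b_j=0\qquad(|\alpha|<M)$$
on $Z$ has fewer than $r$ equations. By Cramer's rule it has a nonzero solution in polynomials $a_j$ of degree $O(d)$. Put $H=\sum_j a_jb_j^p$.

Let $x\in S'$ with $\Delta(x)\ne0$. In $\mathcal O_{Z,x}$ we have
$$b_j^p\equiv b_j(x)\equiv\sum_{|\alpha|<M}\frac{(x-t)^\alpha}{\alpha!}\,\partial^\alpha b_j\pmod{\mathfrak m_x^M}.$$
Thus $H\in\mathfrak m_x^M+I$.

**Case 1.** *$H$ is nonzero on $Z$.* Put $l=\lceil np/M\rceil$. Then $H^l\in\mathfrak m_x^{[p]}+I$ at all such $x$, so $\Delta\varphi(gH^l)$ vanishes on $S'$ for every $g$. Since $\varphi$ induces a nonzero map on the domain $R/I$, this polynomial is nonzero on $Z$ for some reduced monomial $g$. Its degree is at most $nmp/M+O(d)<\varepsilon_ep$, contrary to (2).

**Case 2.** *$H$ is zero on $Z$.* Let $W$ be the span over $\mathbb F_p(Z)$ of the vector $(a_j)$ and all its derivatives. Derivatives of order at most $r$ suffice to span $W$, and $W$ is orthogonal to $(b_j^p)$. Since $W$ is closed under the derivations, the entries of its reduced echelon basis have zero derivatives, so they are $p$th powers. They do not all lie in $\mathbb F_p$, because the $b_j$ are independent. Each entry is a ratio of minors.

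Hence $A=g^pD$ on $Z$, where $A$ and $D$ are polynomials of degree $O(d)$ that are nonzero on $Z$, and $g\in\mathbb F_p(Z)\setminus\mathbb F_p$. Choose a reduced monomial $f$ such that $D_1=\varphi(fD)$ is nonzero on $Z$. Then $A_1=\varphi(fA)$ equals $gD_1$ on $Z$. The polynomial
$$DD_1(AD_1-A_1D)=(g^p-g)D^2D_1^2$$
has degree $O(d)$, is nonzero on $Z$, and vanishes on $Z(\mathbb F_p)$. This again contradicts (2). ∎

## 4. Proof of Theorem 4

We first show that a large set cannot avoid a correspondence that is normal along the diagonal.

**Lemma 5.** *Let $Z$ be absolutely irreducible and $\Gamma$ irreducible over $F$. Let $s,s':\Gamma\to Z$ be morphisms with a common rational section $\sigma$, and suppose that $\Gamma$ is normal at the generic point of $\sigma(Z)$. If $S\subseteq Z(\mathbb F_p)$ is large, then so is $\{\gamma\in\Gamma(\mathbb F_p):s(\gamma),s'(\gamma)\in S\}$.*

*Proof.* Replace $\Gamma$ by its normal locus. The generic fibres of $s$ and $s'$ are normal, irreducible and have a rational point, so they are absolutely irreducible. After shrinking $Z$ and $\Gamma$, both maps are flat with normal, absolutely irreducible fibres of some dimension $r$. Define
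$$Mf(x)=p^{-r}\sum_{s(\gamma)=x}f(s'(\gamma)).$$
Its row and column sums are $1+o(1)$. So $M$ acts as a contraction on the Hilbert space obtained from uniformly bounded functions on $Z(\mathbb F_p)$ and the limit of the normalized inner products.

To a word $w$ in $M$ and $M^*$ corresponds a variety $\Gamma_w$ of paths. It is an iterated fibre product, and is normal and absolutely irreducible. Let $k_w\subseteq F(\Gamma_w)$ be the field generated by the two endpoints. Let $Y_w$ be a variety whose function field is the algebraic closure of $k_w$ in $F(\Gamma_w)$. The general fibre of $\Gamma_w$ over $Y_w$ is absolutely irreducible. By Lang–Weil, the operator $w$ therefore depends only on $Y_w$ and its map to $Z\times Z$.

Choose $w$ with $k_w$ of maximal transcendence degree and, subject to this, with $[F(Y_w):k_w]$ minimal. If $w'$ is obtained from $w$ by inserting letters, then $\sigma$ embeds $\Gamma_w$ in $\Gamma_{w'}$, preserving endpoints. By maximality, $k_{w'}=k_w$, and this field lies in the local ring of $\Gamma_{w'}$ along $\Gamma_w$. That ring is normal, so it contains $F(Y_{w'})$. Restriction embeds $F(Y_{w'})$ in $F(Y_w)$, and by minimality the two fields are equal. So $w$ and $w'$ define the same operator.

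Put $E=M^*M$. For large $j$ we obtain $E^{j+1}=E^j=ME^j$. Thus $E$ is an orthogonal projection, and $M=ME=E$. As $E1=1$,
$$\langle1_S,M1_S\rangle=\|E1_S\|^2\ge\langle1_S,1\rangle^2>0.\qquad∎$$

For $x\in Z\subseteq\mathbb A^n$, let $N_x$ be the restriction of $N(t-x)$ to $Z$. Let $\lambda(Z)$ be the value of $\operatorname{lct}_x(N_x)$ at a general point $x$.

**Lemma 6.** *Let $Z\subseteq\mathbb A^n$ be absolutely irreducible over $F$, and let $0<\theta<1$. Suppose that $w$ is a polynomial of degree at most $(1-\theta)p$ such that $S=\{u\in U:w(u)\ne0\}$ is a large subset of $Z(\mathbb F_p)$. Then $\dim Z\ge1$ and $\lambda(Z)\ge\theta$.*

*Proof.* By Lemma 1, $\sum_Swf=0$ for all $f\in\mathcal P_{\theta p-2}$. Hence
$$\text{no element of }\mathcal P_{\theta p-2}\text{ is nonzero at exactly one point of }S.\tag{3}$$
In particular, $e=\dim Z\ge1$. As $S$ has no collinear pair, $N_x\neq0$ for general $x$. Put $\lambda=\lambda(Z)$.

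Let $x$ be the generic point of $Z$, and let $W$ be the minimal log canonical centre of $N_x$ at $x$. By (L1), $W$ is defined over $F(Z)$ and is normal at $x$. It spreads out to an irreducible variety $\Gamma\subseteq Z\times Z$ that contains the diagonal and is normal at the generic point of the diagonal. On $\Gamma$ we have $N(u-x)=0$. If $\dim W>0$, then Lemma 5 gives two distinct collinear points of $S$. Therefore $W=\{x\}$.

So the threshold is attained by a divisor $E$ with centre $x$. Put $v=\operatorname{ord}_EN_x$. Spreading out a log resolution, we find a dense open set $Z_0\subseteq Z$ at whose points
$$\operatorname{lct}_x(N_x)=\lambda,\qquad\operatorname{lct}_x(N_x^{\,i}\mathfrak m_x^{\,j})\le\frac{\lambda}{i+j/v}\quad(i,j\ge1).$$
We may assume that $Z_0$ is given by $\Delta\ne0$, and that near $Z_0$ the variety $Z$ is cut out by $f_1,\dots,f_{n-e}$ with independent differentials. All these polynomials have bounded degree.

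Suppose that $\lambda<\theta$. Choose positive integers $i,j,l$ with
$$\frac il<\lambda<\frac{i+j/v}{l},\qquad\frac{i+j}{l}<\theta,$$
and put $k=\lfloor p/l\rfloor$. By (L3), applied to an arbitrary point of $Z_0(F)$, the following holds in $\mathcal O_{Z,x}$ for all $x\in Z_0(\mathbb F_p)$:
$$N_x^{\,ik}\notin\mathfrak m_x^{[p]},\qquad N_x^{\,ik}\,\mathfrak m_x^{\,jk}\subseteq\mathfrak m_x^{[p]}.\tag{4}$$

Now consider
$$\Phi=N(t_1^p-t_1,\dots,t_n^p-t_n)=\prod_{s\in\mathbb Z/h}Q(u_{s-1}^p-u_s)\in\mathcal P_{p+1}.$$
At every rational point $x$ we have $\Phi\equiv N(t-x)$ and $t_s^p-t_s\equiv x_s-t_s$ modulo $\mathfrak m_x^{[p]}$. Put $S_0=S\cap Z_0$. Among the polynomials
$$G=(f_1\cdots f_{n-e})^{p-1}\,\Phi^{ik}\prod_{s=1}^n(t_s^p-t_s)^{\beta_s}$$
that are active at some point $x\in S_0$, choose one with $\sum\beta_s$ maximal. By (4), it exists and $\sum\beta_s<jk$.

Maximality gives $G\mathfrak m_y\subseteq\mathfrak m_y^{[p]}$ for all $y\in S_0$. Hence $\kappa(Gf)(y)=f(y)\kappa(G)(y)$ for all $f$ and all $y\in S_0$, and $\kappa(G)(x)\ne0$. Take $f=\prod_s(1-(t_s-x_s)^{p-1})$. Then $\Delta\kappa(Gf)$ is nonzero at $x$ and at no other point of $S$. By Lemma 3 it lies in $\mathcal P_{(i+j)k+O(1)}$. This contradicts (3). ∎

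We now prove Theorem 4. Take $C$ from Theorem 3 with $\varepsilon=1/(8h)$. Suppose that $Z_1,\dots,Z_r$ have been found and do not cover $U$. Choose $P_0$ of bounded degree that vanishes on them but not on all of $U$. Apply Theorem 3 to $\{u\in U:P_0(u)\ne0\}$, obtaining $P$ and $Z$.

Since $|U|=p^{2h}$, we have $\dim Z\le2h$. Since $\operatorname{mult}_xN_x\ge2h$, Lemma 6 with $w=P_0P$ and (L2) give
$$1-\frac1{4h}\le\lambda(Z)\le\frac{\dim Z}{2h}.$$
So $\dim Z=2h$, and $Z$ contains at least $q^2/C$ new points of $U$. The process ends after at most $C$ steps. ∎

We call the resulting varieties $Z_1,\dots,Z_r$ the *components* of $U$. Each meets $U$ in a large set. For a component $Z$, we may now take $w$ of bounded degree, vanishing on the other components but not on $Z$. Lemma 6 then applies for every $\theta<1$, and so
$$\lambda(Z)=1\quad\text{for every component }Z.\tag{5}$$

## 5. Proof of Theorem 1

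### 5.1. Tangent spaces

**Lemma 7.** *Let $Z$ be a component. There is a partition of $\mathbb Z/h$ into the cosets $J$ of a subgroup of order $m$ such that, over $\bar F$,*
$$Z=\prod_JZ_J,\qquad Z_J\subseteq\prod_{j\in J}V_j,$$
*and the tangent space $T_J$ at a general point of $Z_J$ has one of the following forms.*

**(I)** *We have $m=1$, and $T_J$ is a nondegenerate plane.*

**(II)** *We have $m\ge2$. After numbering $J$ cyclically and choosing coordinates in $V_j$ with null cone $b_j^2=a_jc_j$, the space $T_J$ is given by $c_j=a_{j+1}$ for $j\in\mathbb Z/m$.*

*Proof.* Let $T$ be the tangent space of $Z$ at a general point, and write $Q_i=Q(u_i)$. By (5) and (L2), $\prod_iQ_i$ has threshold $1$ along its zero set in $\mathbb P(T)$.

It follows that the $dQ_i$ are independent at the generic point of each component of $\{Q_0=\dots=Q_{h-1}=0\}\subset\mathbb P(T)$. Indeed, codimension less than $h$ would give a threshold less than $1$. In codimension $h$, dependent differentials would give each $Q_i$ weight at least $2$ for suitable weights $(2,\dots,2,1)$, and hence a threshold at most $(2h-1)/(2h)$.

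Let $Y$ be the variety of pairs $(x,v)$, where $x\in Z$ is general and $v\in T_xZ$ is a common zero of the $Q_i$ at which the $dQ_i$ are independent on $T_xZ$. It is smooth over $Z$ of relative dimension $h$. We claim that only $o(q^3)$ rational points of $Y$ lie over $U$.

Otherwise these points form a large subset of an absolutely irreducible component $Y_1$ of $Y$. Let $f_1,\dots,f_h$ be local equations of $Z$. Consider the variety of tuples $((x,v),(x',v'),z,y)\in Y_1\times Y_1\times\mathbb A^1\times\mathbb A^n$ with
$$x'=x+zy,\qquad z^{-1}f_j(x+zy)=0,\qquad Q_i(y)=0\quad\text{for all }i,j.$$
It is smooth along the section $(x',v',z,y)=(x,v,0,v)$, and $zy\ne0$ at a general point of its component through that section. Lemma 5 gives two distinct collinear points of $U$. This proves the claim.

For general $x$, all but $O(p^{h-1})$ null vectors of $T_xZ$ give points of $Y$. So, for a large set of points $x$, the space $T=T_xZ$ contains fewer than $q/2$ rational zeros of $Q$. By Lemma 2,
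$$\sum_{\xi\in T^\perp}\chi(Q(\xi))<-q/2.$$
Thus $Q$ takes a nonsquare value on $T^\perp$. Moreover, by Lang–Weil, $\prod_iQ_i$ is a nonzero constant times a square as a polynomial on $T^\perp$. Let $\delta$ be the dimension of the $\mathbb F_q$-span of $T^\perp$.

Suppose that $\delta=3$. Then each $Q_i$ is irreducible on $T^\perp$. The indices $i$ with $Q_i$ proportional to $Q_0$ form a subgroup of even order, which therefore contains $h/2$. So all values of $B$ on $T^\perp$ lie in $\omega\mathbb F_{\sqrt q}$ for some $\omega\ne0$. The Gram determinant of a basis of $V$ chosen in $T^\perp$ lies in $\omega^3\mathbb F_{\sqrt q}$, and it is $-1/4$ times a square. All elements of $\mathbb F_{\sqrt q}$ are squares in $\mathbb F_q$. Hence $\omega$ is a square, and so are all values of $Q$ on $T^\perp$. This is a contradiction.

If $\delta=1$, we obtain (I).

If $\delta=2$, the span is nondegenerate, since $Q$ is a square on a degenerate plane. So each $Q_i$ is a product of two independent linear forms on $T^\perp$. These $2h$ forms span a space of dimension $h$, and each occurs an even number of times up to scalars. Thus there are exactly $h$ of them, they are independent, and each occurs twice. Every vector of the dual basis is a sum of null vectors in two different factors. These pairs of factors form disjoint cycles, and we obtain (II).

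The normal forms are constructible conditions, and they hold on a Zariski dense set. So one of them holds at a general point. The partition is canonical, hence Galois invariant, and so it consists of cosets. Finally, $Z$ lies in the product of its projections $Z_J$, and this product has dimension $2h$. ∎

### 5.2. Focal divisors

Let $\mathcal L$ be the three-dimensional variety of lines of $\mathcal Q$. The lines of $Q(4,q)$ are the rational points of its Weil restriction, which becomes $\mathcal L^h$ over $\bar F$. The *pencil* of a point $x=(x_j)$ is the set of tuples $\ell=(\ell_j)$ with $x_j\in\ell_j$.

Choose a smooth projective model of $Z_J$ that maps to $\mathcal Q^J$. Let $\widetilde Z_J$ be the bundle of pencils over it, with its map $\pi_J:\widetilde Z_J\to\mathcal L^J$. Let $\pi:\widetilde Z\to\mathcal L^h$ be the product of these maps.

A first-order displacement of $\ell_j$ can be evaluated at $x_j$, giving an element of $V_j/\ell_j$. Here we identify a line with its direction. The kernel of this evaluation is tangent to the pencil of $x_j$. Hence $d\pi_J$ has the same cokernel as
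$$T_J\longrightarrow\bigoplus_{j\in J}V_j/\ell_j.\tag{6}$$
In case (I), the determinant of (6) has simple zeros at the two null directions of $T_J$. In case (II), if $\ell_j$ has direction $(1,s_j,s_j^2)$, its zero divisor is the reduced divisor $\prod_js_j^2=1$. In particular, $\pi$ is dominant and generically finite.

The components of the Jacobian divisor of $\pi_J$ that dominate $Z_J$ are called *focal divisors*. At a general point $(x,\ell)$ of a focal divisor, $d\pi_J$ has corank one. Let $\eta=(\eta_j)$ be the covector annihilating its image. Then, for every $j\in J$,
$$x_j\text{ is the only point of }\ell_j\text{ whose pencil is annihilated by }\eta_j.\tag{7}$$
To see this, note that $\eta$ comes from a covector $\xi$ annihilating the image of (6), and that no $\xi_j$ is null or zero. This is clear in case (I). In case (II), $\xi=\sum\mu_j(c_j-a_{j+1})$ with $\mu_js_j^2=\mu_{j-1}$, so all $\mu_j$ are nonzero. The pencil of any other point of $\ell_j$ evaluates at $x_j$ to $\ell_j^\perp/\ell_j$, on which such a $\xi_j$ does not vanish.

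**Lemma 8.** *Every focal divisor is contracted by $\pi_J$.*

*Proof.* Suppose that a focal divisor $E_0$ maps onto a divisor $D\subset\mathcal L^J$. The Jacobian vanishes simply along $E_0$, so the ramification index is $2$. The covector $\eta$ is conormal to $D$. Let $D^*\subset\mathcal L^h$ be the inverse image of $D$.

Let $Z'$ be any component of $U$, and let $E\subset\widetilde Z'$ be a prime divisor mapping onto $D^*$. Suppose that $E$ is ramified or does not dominate $Z'$. In the second case $E$ is a union of pencils. In either case $\eta$ annihilates the pencil directions at a general point $(y,\ell)$ of $E$. By (7), $y_j=x_j$ for $j\in J$, where $(x,\ell)\in E_0$.

So $E$ projects onto $E_0$, which does not contain a general pencil. Hence $E$ dominates $Z'$, and $Z'$ projects into $Z_J$. Galois conjugation gives $Z'=Z$. The same argument shows that $\pi_J$ has only one ramified point above a general point of $D$. So the inertia groups over $D$ are generated by transpositions.

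Let $H_J$ be generated by the inertia groups over the images of all non-contracted focal divisors of $Z_J$. It is a normal subgroup of the transitive monodromy group of $\pi_J$, and by Galois symmetry it is nontrivial for every $J$. Being generated by transpositions, it is the product of the symmetric groups on its orbits. All orbits have the same size, and each transposition within an orbit generates one of these inertia groups.

Let $\tau_J$ be the orthogonal complement of the $H_J$-invariants in the permutation representation of $\pi_J$. Then $\tau=\bigotimes_J\tau_J$ is a representation of the arithmetic monodromy group of $\pi$ with no geometric invariants. For a line $\ell$ of $Q(4,q)$, put $f(\ell)=\operatorname{tr}\tau(\mathrm{Frob}_\ell)$ on a dense open set, and put $f(\ell)=0$ elsewhere. Since every line contains exactly one point of $O$, Chebotarev's theorem gives
$$\sum_{x\in O}\sum_{\ell\ni x}f(\ell)=\sum_\ell f(\ell)=o(q^3).\tag{8}$$

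Pull the Galois closure of $\pi$ back to $\widetilde Z'$. An inertia group over $D^*$ remains an inertia group if the corresponding divisor $E\subset\widetilde Z'$ is unramified. Since $E$ dominates $Z'$, this group then lies in the geometric monodromy group over the general pencil of $Z'$.

If $Z'\ne Z$, all such $E$ are unramified. The monodromy group over a general pencil therefore contains every $H_J$, and the inner sum in (8) is $o(q)$ for general $x\in Z'$.

If $Z'=Z$, the monodromy group over the pencil of $x$ fixes the sheet given by $x$ itself. It contains all the above transpositions that fix this sheet. Its invariants in $\tau$ therefore form a line, spanned by the projection of that sheet. Frobenius fixes this vector, so the inner sum is $(1+o(1))q$ for general $x\in Z$.

The components cover $U$, so the left side of (8) is $q|U\cap Z|+o(q^3)$. This is impossible, because $U\cap Z$ is large. ∎

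### 5.3. The possible components

**Lemma 9.** *Every component $Z$ is of one of the following kinds.*

**(A)** *In the affine model belonging to some point $\infty'$ of $Q(4,q)$, it is an affine $\mathbb F_p$-subspace.*

**(B)** *The number $q$ is a square, and $Z$ is the inverse image of a Baer subplane under the projection of $\mathcal Q$ from a nondegenerate line of $\mathrm{PG}(4,q)$. The tangent hyperplanes through that line project to the tangent lines of a conic defined over the subplane.*

*Proof.* By Lemma 8, through a general point $(x,\ell)$ of a focal divisor there passes a smooth curve contracted by $\pi_J$. Thus $Z_J\cap\prod_j\ell_j$ contains a smooth curve through $x$, tangent to the kernel of (6).

In case (I), $Z_J$ is therefore a doubly ruled surface. As $\mathcal Q$ contains no planes, it is a hyperplane section of $\mathcal Q$. Taking a rational point of this section as $\infty'$ gives (A).

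Assume (II). We work over $\mathbb C$, near a general point of $Z_J$, which we take as the origin.

**Step 1: $Z_J$ is foliated by products of curves.** The local equations of $Z_J$ have the form
$$c_j=a_{j+1}+R_j(a,b)+\text{terms of higher order},$$
with $R_j$ quadratic. On each of the curves above, $\prod c_j=\prod a_j$. Comparing terms of lowest order gives
$$\sum_j\frac{R_j(a,b)}{a_{j+1}}=0$$
whenever all $a_j\neq0$ and all $b_j^2=a_ja_{j+1}$. The signs of the $b_j$ can be changed independently. It follows that no $R_j$ contains a term $b_kb_l$ with $k\ne l$.

Let $\mathcal D_j$ be the line field $TZ_J\cap V_j$. At the origin it is the $b_j$-axis. What we have just shown says that the direction of $\mathcal D_k$ is constant along $\mathcal D_l$ for $l\ne k$. Hence $\bigoplus\mathcal D_j$ is integrable, and its leaves are products $\prod_jC_j(z)$ of curves $C_j(z)\subset V_j$. Here $z$ runs through a local leaf space $X$ of dimension $m$.

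The forms $a_1,\dots,a_m$ give a basis of $T_z^*X$. Up to scalars, $a_j$ depends only on $z$ and the chosen point of $C_j(z)$. Being also equal to $c_{j-1}$, it depends only on $z$ and the chosen point of $C_{j-1}(z)$. So it depends only on $z$.

**Step 2: the curves are conics whose planes share a line.** Fix $z$, a general direction in $T_zX$, and a point $x$ of the leaf. The direction lifts to $2^m$ tangent directions with null components, given by $b_j=\pm\sqrt{a_ja_{j+1}}$. Each is tangent to one of the curves in $Z_J\cap\prod\ell_j$. We call the image of that curve in $X$ a *path*.

The condition that $C_i(z')$ meets $\ell_i$ near $x_i$ defines a smooth hypersurface in $X$, with tangent hyperplane $a_{i+1}=s_i^2a_i$. Any $m-1$ of these hypersurfaces already cut out the path. So the path does not change when a single pair $(x_j,\ell_j)$ is changed. It therefore depends only on $z$ and the direction.

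Consequently, the surface swept out by $C_j$ along a path contains two lines through each point of $C_j(z)$. It is doubly ruled, so it is an open part of a hyperplane section of $\mathcal Q$. The hyperplane varies with the direction of the path. Hence $C_j(z)$ is an arc of a conic, which is nonsingular because its tangents are not null.

The paths from $z$ fill a set with nonempty interior in $X$. So the planes of any two conics $C_j(z)$ and $C_j(z')$ lie in a common hyperplane. Planes that pairwise meet in lines either share a line or lie in a solid. Our conics sweep out an open part of $\mathcal Q$, so their planes share a line $\Lambda_j$.

Projection from $\Lambda_j$ induces a submersion $\rho_j:X\to\mathbb P^2$ that maps paths into lines. The tangent hyperplanes through $\Lambda_j$ form a conic $\Omega_j$ in the dual plane. It is nonsingular, unless $\Lambda_j$ touches $\mathcal Q$ at a point $\infty_j$, in which case it is a pair of lines. The two members of $\Omega_j$ through $\rho_j(z)$ have the directions $a_j=0$ and $a_{j+1}=0$.

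**Step 3: the projections are related projectively.** Fix $j$. If $m=2$, put $\Sigma=X$. If $m\geq3$, let $\Sigma$ be the surface obtained by requiring $\rho_i$, for each $i\ne j,j+1$, to lie on a chosen general line through $\rho_i(z)$. A path tangent to $\Sigma$ stays in $\Sigma$, and both $\rho_j$ and $\rho_{j+1}$ are local isomorphisms on $\Sigma$.

Thus $g=\rho_{j+1}\circ(\rho_j|_\Sigma)^{-1}$ maps an open family of lines into lines. By the local fundamental theorem of projective geometry, $g$ is a projectivity. It maps $\Omega_j$ to $\Omega_{j+1}$, since $a_j$ and $a_{j+2}$ are proportional on $\Sigma$.

Suppose that $m\ge3$. The leaves of the foliation $a_{j+1}=0$ of $X$ are parametrized both by an arc of $\Omega_j$ and by an arc of $\Omega_{j+1}$, and $g$ induces the resulting identification of these arcs. Varying $\Sigma$ changes $g$ but not this identification. A projectivity is determined by its restriction to an arc of a nonsingular conic, so every $\Omega_j$ is a pair of lines.

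Whenever the $\Omega_j$ are pairs of lines, move each $\infty_j$ to infinity. The projections become linear maps. The map $g$ preserves the line at infinity, which is the singular point of the dual conic, so $g$ is affine. The identifications of arcs then give $m$ independent affine equations for $Z_J$. So $Z_J$ is an affine subspace.

The lines $\Lambda_j$ are determined by $Z$, so they are the conjugates of one line defined over $\mathbb F_q$. In the singular case we obtain (A). In the remaining case $m=2$, the cosets are $\{j,j+h/2\}$, and $Z_J$ is given by $\rho_{j+1}=g\rho_j$. The $\sqrt q$-Frobenius preserves $Z_J$ and exchanges its two factors. Hence $w\mapsto g^{-1}(w^{\sqrt q})$ is a Baer involution preserving the conic, which gives (B). ∎

In both cases, a general product of lines $\prod_i\ell_i$ meets $Z$ in exactly one point. In case (A) this follows from (6). In case (B) it holds because two general lines of a plane meet once. So $\pi$ is birational.

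### 5.4. There is only one component

**Lemma 10.** *The set $U$ has exactly one component.*

*Proof.* Suppose that $Z\ne Z'$ are components. For general $\ell\in\mathcal L^h$, let $\alpha(\ell)\in Z$ and $\beta(\ell)\in Z'$ be their points on $\prod\ell_i$. By Galois symmetry, $\alpha(\ell)$ and $\beta(\ell)$ differ in every factor.

For general $y\in Z'$, let $W_y$ be the variety of pairs $(\ell,\ell')$ with $\ell$ in the pencil of $y$ and $\ell'$ in the pencil of $\alpha(\ell)$. It is absolutely irreducible of dimension $2h$. Define $f_y:W_y\dashrightarrow Z'$ by $f_y(\ell,\ell')=\beta(\ell')$.

The preimages of a general point $y'$ correspond to isolated points of $Z$ on the product of the conics $\mathcal Q\cap y_i^\perp\cap y_i'^\perp$. A conic has the class of two lines, and $\pi$ is birational. So there are at most $2^h$ such points.

Let $y'$ tend to $y$ in a general direction $v\in T_yZ'$. The $i$th conic tends to the pair of lines through $y_i$ orthogonal to $v_i$. The $2^h$ resulting products of lines form the cover of the space of directions given by the square roots of the $Q(v_i)$. The normal forms in Lemma 7 show two things:

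- The $Q(v_i)$ are independent modulo squares, so this cover is irreducible.
- A general member of the pencil of $y$ occurs in it. In case (II), choose the $a_i$ freely and solve $2s_ib_i=a_{i+1}+s_i^2a_i$.

So each of the $2^h$ products meets $Z$ transversally, at a point that differs from $y$ in every factor. These points deform to $2^h$ preimages of $y'$. Therefore $f_y$ has degree $2^h$, and loops in an arbitrarily small neighbourhood of $y$ permute its sheets transitively.

For general $y''$, the irreducible cover $f_{y''}$ is finite and unramified over a neighbourhood of $y$, so these loops fix its sheets. Hence the fibre product of $f_y$ and $f_{y''}$, over a dense open subset of $Z'$, is absolutely irreducible.

Let $k(y,y')$ be the number of rational preimages of $y'$ under $f_y$ for general $(y,y')$, and let it be zero otherwise. By Lang–Weil, for general $(y,y'')$,
$$\sum_{y'}(k(y,y')-1)(k(y'',y')-1)=o(q^2).$$
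Put $S'=U\cap Z'$. The Cauchy–Schwarz inequality gives
$$\sum_{y,y'\in S'}k(y,y')=|S'|^2+o(q^4).$$

For $u\in Z(\mathbb F_p)$, let $d(u)$ be the number of general rational lines $\ell$ with $\alpha(\ell)=u$ and $\beta(\ell)\in S'$. Then $\sum d(u)=q|S'|+o(q^3)$ and $\sum d(u)^2=|S'|^2+o(q^4)$. Therefore
$$\sum_{u\in Z(\mathbb F_p)}\bigl(d(u)-|S'|/q\bigr)^2=o(q^4).$$
But $d(u)=0$ for $u\in U\cap Z$, and both $U\cap Z$ and $S'$ are large. This is a contradiction. ∎

### 5.5. End of the proof

By Lemma 10, $U$ lies on a single component $Z$.

Suppose that $Z$ is of kind (B). The Baer subplane is covered by the $\sqrt q+1$ tangent lines and the $(q-\sqrt q)/2$ interior points of its conic. Their inverse images are tangent hyperplanes and planes, each containing at most $q+1$ points of $O$. So $|U|\le(\tfrac12+o(1))q^2$, which is false.

Hence $Z$ is of kind (A). In the affine model at $\infty'$ we may take it to be an $\mathbb F_p$-subspace $T$ of size $q^2$. At most $q+2$ points of $O$ lie outside $T$, namely $\infty$ and points in the tangent hyperplane at $\infty'$. If $T$ contained a null vector $v$, then each coset of $\mathbb F_pv$ would contain at most one point of $O$, which is impossible. So $K=T\cup\{\infty'\}$ is an ovoid.

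If $O\ne K$, then collinearity between $O\setminus K$ and $K\setminus O$ is a $(q+1)$-regular bipartite graph with at most $q+2$ vertices on each side. Three vertices on one side then have at least $q-1>2$ common neighbours. This is impossible, so $O=K$.

By Lemma 7, $T$ contains a subspace $\mathbb F_qv$. Write $T=\mathbb F_qv\oplus T'$ with $T'\subseteq v^\perp$ and $|T'|=q$. Since $T$ has no null vector, $-Q(t)/Q(v)$ is a nonsquare for every nonzero $t\in T'$.

If $Q(v)$ is a square, we may assume that $v=(0,1,0)$. Then $T'$ is the graph $c=f(a)$ of an additive map with $f(a)/a$ a nonsquare for all $a\neq0$. Carlitz [9] proved that a permutation of $\mathbb F_q$ fixing $0$ and $1$ and preserving the quadratic character of differences is a field automorphism. So $f(a)=\nu a^{p^k}$ with $\nu$ a nonsquare, and $O=K_k$.

If $Q(v)$ is a nonsquare, then $v^\perp$ is isometric to $\mathbb F_{q^2}$ with its norm form, and all nonzero differences in $T'$ have the same quadratic character in $\mathbb F_{q^2}$. Blokhuis [6] proved that such a set of size $q$ is an affine $\mathbb F_q$-line. So $T$ is an $\mathbb F_q$-plane, and $O$ is an elliptic quadric. ∎

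## 6. Proof of Theorem 2

The maps $(a,b,c)\mapsto(a,\mu b,\mu^2c)$ show that the class of $K_k$ does not depend on $\nu$. Exchanging $a$ and $c$ shows that $K_k$ is equivalent to $K_{h-k}$.

The component of $K_k$ has the equations $c_i=\nu^{p^i}a_{i+k}$. For $k=0$, it does not project onto $V_i$. For $k\ne0$ it does, and its projection to $V_i\times V_j$ with $i\ne j$ fails to be surjective exactly when $j-i=\pm k$.

An automorphism of $Q(4,q)$ is semilinear, so it acts on $\mathcal Q^h$ by projectivities and a cyclic shift of the factors. For large $p$, if it maps $K_k$ to $K_l$, then it maps the first component to the second, since the two varieties then share $(1-o(1))q^2$ points. Hence $l\equiv\pm k\pmod h$. With Theorem 1, this gives exactly $\lfloor h/2\rfloor+1$ classes.

The graph in [12, Theorem 6] is obtained from $Sp(4,q)$ by deleting the edges inside the spread lines. Two vertices have no common neighbour if they lie on the same spread line, and they have $q-1$ otherwise. So the graph determines the spread and $Sp(4,q)$. Its isomorphism classes therefore correspond to the classes of spreads.

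The graph in [12, Theorem 7] depends on a division of the spread into two equal halves. If $v=(q+1)(q^2+1)$, its two numbers of common neighbours are $v/2-q^2-q$ and $q^2-q$. These are different, so the graph determines the division of the points and $Sp(4,q)$. Each spread has $\frac12\binom{q^2+1}{(q^2+1)/2}$ divisions, there are boundedly many classes of spreads, and the automorphism group of $Sp(4,q)$ has order $q^{O(1)}$ (see [8]). This gives $2^{q^2-O(\log q)}$ graphs. ∎

## 7. Further discussion

The proof gives no explicit value of $p_0(h)$, and it says nothing when $p$ is fixed and $h$ grows. Large characteristic is used in Theorem 3, in the comparison (L3), and in the point counts. Since all known exceptions with $q$ odd have characteristic $3$, the first question is the following.

**Problem 1.** Does Theorem 1 hold for all $p\ge5$? As a first step, can $p_0(h)$ be chosen independently of $h$?

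Theorem 3 applies to arbitrary point sets. To use it we needed the vanishing of sums of polynomials whose degree is proportional to $p$, as in Lemma 1. For background on ovoids and spreads in other polar spaces, see [11]. The constructions in [12] also use symplectic spreads of higher dimension, which leads to a second question.

**Problem 2.** For fixed $e$ and $h$, does the analogue of Theorem 4 hold for symplectic spreads of $\mathrm{PG}(2e-1,p^h)$? In particular, can the symplectic spreads of $\mathrm{PG}(5,p)$ be classified for large primes $p$?
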